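\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\setm}{\smallsetminus}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\crn}{cr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{The Crossing Number of a Knot with Bounded Distortion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A bound on the distortion of a knot does not bound its crossing number, as connect sums of trefoils show. We prove that tangle decompositions account for all such examples: the crossing number of a tame knot is at most a constant, depending only on its distortion, times the total number of its prime summands and of its disjoint, nonparallel essential tangle spheres. Hence distortion tends to infinity along every sequence of distinct knot types with bounded bridge number, tunnel number or hyperbolic volume. The proof surrounds the knot with nested spheres and compresses them along short curves.
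\end{abstract}

\maketitle

The distortion of a space curve is the largest factor by which distance along the curve exceeds distance through space. Gromov~\cite[p.~114]{Gro} asked whether a single bound on distortion suffices for all knot types. Denne and Sullivan~\cite{DS} showed that a nontrivial tame knot needs distortion at least $5\pi/3$, and proposed looking for a lower bound that grows with the complexity of the knot. They also described the obstacle. Connect sums of any number of trefoils can be tied with uniformly bounded distortion, and so can an infinite family of prime knots found by O'Hara~\cite{OHa}. Thus neither crossing number nor bridge number can serve by itself.

Pardon~\cite{Par} answered Gromov's question by proving that the torus knot $T_{p,q}$ needs distortion at least $\min(p,q)/160$. Further lower bounds come from branched covers, in work of Gromov and Guth~\cite{GG}, and from bridge distance, in work of Blair, Campisi, Taylor and Tomova~\cite{BCTT}. Vasudevan~\cite{Vas} treated the connect sums $T_{p,p+1}\#K$. All these arguments count how often the knot must meet spheres, and none gives more than a constant times the bridge number. They therefore leave open whether distortion is unbounded on two-bridge knots, or even on the knots $T_{2,q}$ singled out in~\cite{Par,Vas}.

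Here we show that the obstacle just described is essentially the only one. Let $s(K)$ be the number of prime summands of~$K$. Let $e_N(K)$ be the largest number of disjoint, nonparallel incompressible spheres, each meeting $K$ in at least $4$ and at most $N$ points. We prove in Theorem~\ref{thm:main} that every tame knot of distortion at most~$D$ has crossing number
\[
\crn(K)\le C(D)\,\bigl(s(K)+e_{1200D}(K)\bigr).
\]
Up to a constant factor, the reverse inequality holds for all knots, by Kneser--Haken finiteness. So one measure of complexity that does force distortion is the number of crossings \emph{per essential sphere}.

With a theorem of Eudave-Mu\~noz and Shor~\cite{EMS}, this shows that only finitely many knot types have both bounded distortion and bounded tunnel number. The same holds with bridge number or hyperbolic volume in place of tunnel number. Gromov's question thus has a negative answer in \emph{every} infinite family of two-bridge knots, of torus knots, of closed braids on a fixed number of strands, or of knots with no closed essential surface in their complements.

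Our argument starts, like Pardon's, by cutting space into boxes whose faces meet the knot only a few times. We arrange in addition that each piece meets just one strand of the piece before it. This is a form of the control on strands that Vasudevan~\cite{Vas} calls diametrical distortion, and it rules out parallel spheres with four or more punctures. Next we compress the boundaries of the pieces, as is done in~\cite{BCTT}. The main difficulty is that the compressing curves might become ever longer from one scale to the next. To prevent this we adapt the short meridian theorem of Matou\v{s}ek, Sedgwick, Tancer and Wagner~\cite{MSTW}, which rests on the average length estimate of Jaco and Rubinstein (see~\cite{JSe}). That theorem finds a short curve only after re-embedding the manifold. Our control on strands lets us keep the re-embedding fixed on the spheres that matter.

We have not estimated $C(D)$, and our method is unlikely to give a realistic rate of growth. Studer's examples~\cite{Stu}, which realize $T_{2,q}$ with distortion $O(q/\log q)$, show that $C(D)$ must grow faster than linearly. We also do not know whether, for fixed distortion, crossing number is bounded by a linear function of bridge number.

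\section{Definitions and background}

Our knots are tame and rectifiable. If $d(p,q)$ denotes the length of the shorter arc of $K$ between $p$ and~$q$, the \emph{distortion} is $\delta(K):=\sup d(p,q)/|p-q|$. We write $M$ for the exterior of $K$ in $S^3=\R^3\cup\{\infty\}$.

\begin{definition}
A \emph{punctured sphere} is a sphere meeting $K$ transversally in a nonempty set of \emph{punctures}. When we speak of curves on it, of compressions, or of parallelism, we mean its intersection with~$M$. A curve in a surface is \emph{essential} if it bounds no disk there; thus peripheral curves are essential. We let $e_N(K)$ be the largest number of disjoint, pairwise nonparallel, incompressible punctured spheres, each having between $4$ and $N$ punctures.
\end{definition}

Let $X$ be a submanifold of $M$ cut off by a union $\Sigma$ of disjoint punctured spheres, so that $\partial X$ consists of $\Sigma$ and some meridional annuli. Then $X$ is irreducible, because a ball in $M$ cannot contain a punctured sphere. For the rest of this section, suppose $\Sigma$ is incompressible in~$X$.

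Surfaces in $X$ will be properly embedded, with boundary in the interior of~$\Sigma$. None is a M\"obius band, since capping it off in a sphere of $\Sigma$ would give a projective plane in~$S^3$. A surface is \emph{essential} if it has no sphere or disk components, is incompressible, and has no boundary compression along an arc of~$\Sigma$.

We use three known results. The first combines the characteristic submanifold theorem~\cite{JSh,Joh} with the annulus theorem~\cite[Ch.~VIII]{Jac}. Twisted $I$-bundles do not appear because they contain M\"obius bands.

\begin{theorem}\label{thm:jsj}
There is a subsurface $\Phi\subset\Sigma$, bounded by essential curves, into which the boundary of any essential annulus can be isotoped. The components of $\Phi$ other than annuli are the lids $F\times\{0,1\}$ of disjoint products $F\times[0,1]\subset X$. Moreover, two disjoint essential curves in $\Sigma$ that are freely homotopic in $X$ cobound an annulus.\qed
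\end{theorem}

The second goes back to Jaco and Oertel~\cite{JO}. We quote it from \cite[Thm.~4.1.36]{Mat}, with boundary pattern~$\partial\Sigma$.

\begin{theorem}\label{thm:summands}
Triangulate $X$ with $\Sigma$ as a subcomplex. A connected essential surface is isotopic, keeping its boundary in $\Sigma$, to a normal surface. If $P$ has least weight among these normal surfaces, then each component of each normal summand of $P$ is essential.\qed
\end{theorem}

The third is the main result of~\cite{EMS}. It is needed only for the final corollary.

\begin{theorem}\label{thm:ems}
In a compact orientable irreducible $3$-manifold of Heegaard genus $g$, the number of disjoint, nonparallel incompressible surfaces with first Betti number less than $b$ is bounded in terms of $g$ and $b$ alone.\qed
\end{theorem}

We write $i(\cdot,\cdot)$ for geometric intersection number, and record a standard fact.

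\begin{lemma}\label{lem:arcs}
Let $P\subset X$ be a two-sided essential surface, and let $A\subset X$ be an annulus bounded by essential curves $\sigma,\sigma'$. Suppose $P$ and $A$ are transverse, with boundaries in minimal position. Then every arc of $P\cap A$ joins $\sigma$ to~$\sigma'$, so $i(\partial P,\sigma)=i(\partial P,\sigma')$. Furthermore, no path in $P$ joining two different arcs of $P\cap A$ is homotopic, relative to its endpoints, to a path in~$A$.
\end{lemma}

\begin{proof}
If either claim fails, we get a path in $P$ that joins two distinct points of one curve of $\partial A$ and is homotopic into that curve. Since $P$ is essential, the loop theorem (applied to the double of $X$ along $\Sigma$) shows the path is also homotopic into~$\partial P$. Since $\Sigma$ is incompressible, the resulting paths in $\partial A$ and $\partial P$ are homotopic in~$\Sigma$. This contradicts minimal position.
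\end{proof}

\section{Nested spheres}

From now on $D\ge2$ is an integer and $\delta(K)\le D$. A quantity is \emph{bounded} if it is bounded in terms of $D$ alone. Set
\[
N:=1200D,\qquad \eta:=\frac1{24000D},\qquad \Lambda:=240000D^2 .
\]

Start with an axis-parallel cube that contains $K$ in its interior and whose side is at most twice the diameter of~$K$. Cut it repeatedly into closed \emph{boxes}, dividing each box in two by a plane perpendicular to a longest side and meeting that side in its middle third. The \emph{size} $|B|$ of a box is the length of its longest side. The shortest side is always at least $|B|/3$, and three generations multiply the size by at most~$2/3$. The points of $K$ on the boundary of a polyhedron are its \emph{punctures}.

\begin{lemma}\label{lem:cuts}
The plane $\Pi$ cutting each box $B$ can be chosen so that:
\begin{enumerate}
\item[(i)] $K$ meets $\Pi\cap B$ in at most $100D$ points, and crosses $\Pi$ at each of them;
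\item[(ii)] every puncture of $B$ is at distance at least $\eta|B|$ from $\Pi$;
\item[(iii)] if $p\in K\cap\Pi\cap B$ and $0<\Lambda\rho\le\rho'\le|B|$, then the two open arcs reached from $p$ by traveling a length between $\rho$ and $\rho'$ do not both lie strictly on the same side of~$\Pi$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $K$ meets $B$, that $|B|=1$, and, by induction, that $B$ has at most $600D$ punctures. The set $K\cap B$ lies within arclength $2D$ of any one of its points. Parametrize $K$ periodically by arclength, and let $I$ be the parameter interval of length $5D$ centered at such a point. Let $f\colon I\to\R$ be the coordinate of $K$ along the side being cut. It is $1$-Lipschitz, so $\int\#f^{-1}(u)\,du\le5D$.

For $x\in I$, consider the levels $u$ for which $x$ is the first minimum point of $f$ on a component of $\{f<u\}$ that contains no endpoint of~$I$. Let $\pi(x)$ be the measure of this set of levels. Each such component has its left end in $f^{-1}(u)$, so $\sum_x\pi(x)\le5D$. Define $\pi'(x)$ in the same way using~$-f$. Now discard a level $t$ if:
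\begin{enumerate}
\item it has more than $100D$ preimages, or one at which $f$ fails to have a nonzero derivative;
\item it is within $\eta$ of the coordinate of a puncture of $B$;
\item $f^{-1}[t-y,t+y]$ has measure more than $400Dy$ for some $y>0$;
\item $0\le t-f(x)\le\pi(x)/(200D)$ for some $x$ with $\pi(x)>0$, or $0\le f(x)-t\le\pi'(x)/(200D)$ for some $x$ with $\pi'(x)>0$.
\end{enumerate}
Each rule removes a set of measure at most $1/20$; for the third this is the Hardy--Littlewood maximal inequality. So some level $t$ in the middle third survives, and its plane satisfies (i) and~(ii).

Suppose (iii) fails, say with $f>t$ on both arcs, and identify $p$ with its parameter. Each arc has length at least $\rho'/2$, so by the third rule it rises above $t+y$, where $y:=\rho'/(1200D)$. Let $x$ be the first minimum point of $f$ on $[p-\rho,p+\rho]$. For $f(x)<u\le t+y$, the component of $\{f<u\}$ containing $x$ lies within $(p-\rho',p+\rho')$, and $x$ is its first minimum point. Thus $\pi(x)\ge y$. But then $0\le t-f(x)\le\rho\le y/(200D)$, so the fourth rule discarded~$t$.
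\end{proof}

Every box now has at most $600D$ punctures, all interior to its faces. If $p$ is a puncture of $B$, the descendants of $B$ containing $p$ form a chain. For any descendant $A$ of $B$, property (ii) gives
\begin{equation}\label{eq:far}
\dist(p,A)\ge\eta|A|\quad\text{if }p\notin A,\qquad
\dist\bigl(p,\overline{B\setm A}\bigr)\ge\eta|A|\quad\text{if }p\in A.
\end{equation}

The punctures on one face may still form a tight cluster. To separate them in boundedly many steps, we must be able to skip many scales at once. Fix a bounded number $g$ such that $g$ generations multiply size by at most $\eta/(2D\Lambda)$.

\begin{definition}
A descendant $A'$ of a box $A$ is a \emph{notch} of $A$ if it contains a puncture $p$ of $A$ along with all punctures of $A$ at distance less than $\eta|A|$ from~$p$. A \emph{cell} is either a box $A$ or a set $\overline{A\setm A'}$, where $A'$ is a notch at least $g$ generations below~$A$. In both cases its generation is that of~$A$. A cell $C'\subset C$ is \emph{simple in~$C$} if $K\cap C'$ lies in a single component of $K\cap C$.
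\end{definition}

A notch this small meets $\partial A$ in a disk. So every cell is a ball with at most $N$ punctures.

\begin{lemma}\label{lem:notch}
Let $A'$ be a notch at least $3g$ generations below~$A$. In the chain between them, let $A_1$ be $g$ generations below $A$, and let $A_2$ be $g$ generations above~$A'$. Then $H:=\overline{A_1\setm A_2}$ is a cell, and is simple in $\overline{A\setm A'}$.
\end{lemma}

\begin{proof}
Let $p$ be as in the definition of a notch. By~\eqref{eq:far}, a puncture of $A_1$ closer than $\eta|A_1|$ to $p$ is a puncture of $A$, and hence lies in~$A'$. So $A_2$ is a notch of $A_1$, and $H$ is a cell.

Set $\rho:=2D|A'|$ and $\rho':=\eta|A|$, so that $\rho'\ge\Lambda\rho$. Consider the two open arcs of points $x$ with $\rho<d(p,x)<\rho'$. They miss $A'$, whose points on $K$ have $d(p,x)<\rho$, and therefore they miss~$\partial A$. Together they contain $K\cap H$, because any $x\in K\cap H$ satisfies
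\[
\rho<\eta|A_2|\le d(p,x)\le2D|A_1|<\rho' .
\]
By Lemma~\ref{lem:cuts}(iii), applied to the plane of the face containing $p$, at most one of the two arcs lies in~$A$.
\end{proof}

\begin{lemma}\label{lem:refine}
Every cell is a union of boundedly many cells of later generations, which have disjoint interiors and are simple in it.
\end{lemma}

\begin{proof}
First consider a box~$B$. If $A$ is $B$ or a descendant of it, and contains at most one puncture of $B$, then each box $g$ generations below $A$ is simple in~$B$. Indeed, two points of $K$ in such a box are joined by an arc shorter than $\eta|A|$. By~\eqref{eq:far} this arc meets $\partial B$ at most once, so it stays in~$B$.

The boxes containing two or more punctures of $B$ form a finite tree. It is a union of at most $N$ chains, along each of which the set of these punctures is constant. By~\eqref{eq:far}, the last box of such a chain is a notch of the first, if they differ. From each chain of at least $3g$ steps, take the cell given by Lemma~\ref{lem:notch}; it is simple in~$B$. The rest of $B$ consists of boundedly many boxes branching off the tree, each containing at most one puncture of~$B$. Subdivide these $g$ times.

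A cell $\overline{A\setm A'}$ is the union of the boxes branching off the chain from $A$ to~$A'$. If there are at least $3g$ of these, replace all but $2g$ of them by the cell of Lemma~\ref{lem:notch}. Subdivide each remaining box as in the first case.
\end{proof}

A \emph{marking} of a punctured sphere is an identification, up to isotopy, with a standard sphere having the same number of punctures.

\begin{proposition}\label{prop:spheres}
Let $\ell\ge1$ be given. After an isotopy of $K$, there is a family of disjoint, marked punctured spheres, each with at most $N$ punctures, having the following properties.
\begin{enumerate}
\item[(a)] Under inclusion, their balls form a forest with boundedly many roots and bounded branching. Its levels are numbered from $0$, their number is a multiple of $\ell$, and all leaves are on the last level.
\item[(b)] The part of $K$ in each ball lies in a single component of the part of $K$ in the parent ball.
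\item[(c)] The tangle outside the roots, and the tangle between any sphere and its children, belong to a finite list of marked homeomorphism types depending only on~$D$.
\item[(d)] For each sphere in the last $\ell$ levels, the part of $M$ inside it has cyclic image in~$\pi_1(M)$.
\end{enumerate}
\end{proposition}

\begin{proof}
As roots take the boxes of the twelfth generation that meet~$K$; they have smaller diameter than~$K$. As children of a cell take the cells from Lemma~\ref{lem:refine} that meet~$K$. All these cells have punctures, and their diameters tend uniformly to zero with the level. Because $K$ is locally flat and compact, any sufficiently small set meeting $K$ lies in a ball that meets $K$ in one unknotted arc. (This is how short secants are shown to be inessential in~\cite{DS}.) So we can stop at a level deep enough for~(d).

Only finitely many punctures remain, and $K$ crosses a face at each. Since $K$ is tame, an arbitrarily small isotopy makes it polygonal and perpendicular to the faces at the punctures, without creating new ones. For the local straightening, see~\cite[\S2.3]{Par}. Now move the faces of each cell inward by a tiny amount that increases with its level. The resulting spheres are disjoint and satisfy (a), (b) and~(d).

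Between a sphere and its children, $K$ consists only of short segments through the punctures. This tangle is therefore described by boundedly many coordinates of corners and punctures. Increasing piecewise-linear maps of the three axes take these coordinates to consecutive integers, leaving finitely many possibilities. To mark a sphere, normalize its own cell in this way, and use a fixed marking for each normalized cell. The normalizing maps form a convex set, so the marking is well defined and is respected by all such changes of coordinates. The same argument applies outside the roots, giving~(c).
\end{proof}

\section{Products and annuli}

Fix one sphere of the family. Its $j$th \emph{layer} $R_j$ is the union of its descendants $j$ levels down, and $U_j$ is the region they bound. We will compress layers along disks in $M$ whose interiors miss all the spheres, keeping the same names. This cuts $U_j$ along a disk or adds a $2$-handle to it. Each new sphere still has punctures, the regions stay nested, and $K\cap U_j$ does not change. Thus the following consequence of~(b) persists:
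\begin{equation}\label{eq:local}
\text{\emph{the punctures of any one sphere of $R_j$ lie on an arc of $K$ interior to $U_{j-1}$.}}
\end{equation}
This property excludes all but the smallest products that cross a layer.

\begin{lemma}\label{lem:product}
Let $Q$ be a punctured sphere disjoint from the interior of $U_{j-1}$, and let $Q'$ be a sphere of a layer $R_l$ with $l>j$. Suppose $R_j$ is incompressible in an irreducible submanifold $Y\subset M$. Then $Y$ contains no product $Z=F\times[0,1]$ such that $F$ is a four-holed sphere, $Z\cap Q=F\times0$, $Z\cap Q'=F\times1$, and each curve of $\partial F\times0$ is homotopically nontrivial in~$Y$.
\end{lemma}

\begin{proof}
By~\eqref{eq:local}, the punctures of a sphere $S$ of $R_j$ lie on an arc $\kappa$ missing $Q$, while those of $Q'$ lie on an arc $\kappa'$ missing~$S$. Since $\kappa\setm\kappa'$ has at most two components, the punctures of $S$ lie in at most two components of $K\setm(Q\cup Q')$.

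Suppose $Z$ exists. The four annuli $\partial F\times[0,1]$, capped by disks in $Q$ and $Q'$, bound disjoint balls $E_1,\dots,E_4$. These balls and $Z$ fill the shell between $Q$ and~$Q'$. Isotope $R_j$ in $Y$, away from $Q\cup Q'$, to meet the annuli in as few circles as possible. The circles are then cores, and each component of $R_j\cap Z$ is parallel to $F\times\frac12$ by~\cite[\S3]{Wal}.

Since $R_j$ separates $Q$ from $Q'$, one of its spheres $S$ meets~$Z$. The punctures of $S$ lie in at most two of the balls, so we may assume none lies in $E_1\cup E_2$. No component of $S\cap(E_1\cup E_2)$ is a disk, because the cores are nontrivial in~$Y$. So each such component meets $S\cap Z$ in at least two circles. Each component of $S\cap Z$ in turn meets $E_1\cup E_2$ in two circles. The graph dual to the circles on $S$ therefore contains a cycle, which is impossible on a sphere.
\end{proof}

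\begin{definition}
A \emph{buffer} is the part $X$ of $M$ between layers $R_j$ and $R_{j+16\nu}$, where one of these two layers has at most $\nu$ punctures. We call them $\Sigma_0$ and $\Sigma_1$, in either order, and set $\Sigma:=\Sigma_0\cup\Sigma_1$. The buffer is \emph{incompressible} if all of its $16\nu+1$ layers are incompressible in~$X$.
\end{definition}

An annulus may well run through a buffer from one end to the other. But essential surfaces can cross it only rarely.

\begin{lemma}\label{lem:rare}
In an incompressible buffer, let $A$ be an annulus joining essential curves $\sigma_0\subset\Sigma_0$ and $\sigma_1\subset\Sigma_1$. Then any connected two-sided essential surface $P$ satisfies $i(\partial P,\sigma_1)\le|\chi(P)|/(2\nu)$.
\end{lemma}

\begin{proof}
Suppose $r:=i(\partial P,\sigma_1)>0$. By Lemma~\ref{lem:arcs}, after removing inessential circles we may assume $P\cap A$ consists of $r$ spanning arcs of~$A$. Isotope the interior layers so that they are transverse to $P$ and meet $A$ in core circles, each crossing every arc once.

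Suppose a layer meets $P$ in a circle that is inessential in~$P$. The circle then bounds a disk in the layer. If this disk met $A$, it would do so in an arc whose ends lie on two different arcs of $P\cap A$. Part of the circle would then be a path of the kind forbidden by Lemma~\ref{lem:arcs}. So the disk misses $A$, and we can remove all such circles by isotopies away from~$A$. The layers now cut $P$ into pieces with $\chi\le0$.

Using every second layer, cut $X$ into $8\nu$ slabs. It suffices to show that the part $P'$ of $P$ in each slab has $\chi(P')\le-r/4$. Choose an annulus $A'\subset A$ crossing the slab from one end to the other, and cut $P'$ along the $r$ arcs of $P'\cap A'$. If a resulting piece has $a$ sides on these arcs, assign it the number $\chi-a/2$. These numbers add up to $\chi(P')$. Each arc joins the two ends of the slab, so $a$ is even. Hence the number is $0$ for a \emph{rectangle} (a disk with $a=2$) and is at most $-a/4$ for any other piece. We are done unless some arc has rectangles on both sides.

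In that case, the union of $A'$ with the two rectangles is the product of a graph with an interval. At each end of the slab, this graph lies in a sphere and consists of a circle with one arc attached on each side. Because the circle separates, each of these arcs joins points on two different arcs of $P\cap A$. A neighborhood of the graph is a four-holed sphere, and by Lemma~\ref{lem:arcs} none of its boundary curves is null-homotopic in~$X$. This contradicts Lemma~\ref{lem:product}, applied to the layer in the middle of the slab.
\end{proof}

\section{Short compressing curves}

Call a homeomorphism of a buffer \emph{admissible} if it is the identity on $\Sigma_0$ and near~$K$. The proof of the next result follows the scheme of~\cite{MSTW}. What is new is the use of Lemmas~\ref{lem:product} and~\ref{lem:rare} to keep $\Sigma_0$ fixed.

\begin{proposition}\label{prop:short}
For each incompressible buffer $X$ there is a finite set $\cC$ of curves in $\Sigma_1$ with the following property. Let $P\subset X$ be a connected essential planar surface with $n+1\ge2$ boundary curves, of which $n$ specified ones lie in~$\Sigma_1$. Then some admissible homeomorphism takes one of these $n$ curves to a curve in~$\cC$.
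\end{proposition}

\begin{proof}
In this proof, $O(n)$ denotes a quantity at most $n$ times a constant depending only on~$X$. We freely replace $P$ by its images under admissible homeomorphisms.

Apply Theorem~\ref{thm:jsj}. By Lemma~\ref{lem:product}, a product with one lid in each of $\Sigma_0$ and $\Sigma_1$ has pairs of pants as lids. Choose a pants decomposition $\cP$ of $\Sigma_1$, counting the peripheral curves as members. We require that it contain the boundary curves of $\Phi\cap\Sigma_1$, up to isotopy, and that it agree on the two lids of each product with both lids in~$\Sigma_1$. For $\sigma\in\cP$ and a surface $G$, set $m_\sigma(G):=i(\partial G,\sigma)$.

Triangulate $X$ so that $\Sigma$ is a subcomplex with all its vertices on~$\partial\Sigma$. Closed normal curves in $\Sigma$ are then reduced loops in the dual graph. Thus they are essential, and each isotopy class has just one normal representative. Intersection number with a fixed curve is a rational piecewise-linear function of the normal coordinates of a multicurve (see~\cite{FLP}). So the normal surfaces with boundary in $\Sigma$ are the lattice points of finitely many rational cones, on each of which every $m_\sigma$ is linear. Fix a finite generating set for the lattice points of each cone.

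Put $P$ in least-weight normal form, and write it as a sum of generators of one cone. By Theorem~\ref{thm:summands}, all components of summands have $\chi\le0$. Since $\chi(P)=1-n$, fewer than $n$ terms of the sum have $\chi<0$. The other terms are unions of essential annuli and tori.

\smallskip\emph{Intersection numbers.}
Suppose $\sigma\in\cP$ is not a nonperipheral curve of a lid. Then $m_\sigma$ vanishes on all essential annuli, so $m_\sigma(P)=O(n)$.

Now consider a product $F\times[0,1]$ with both lids in~$\Sigma_1$. By what we just showed, after an isotopy $\partial P$ meets $F\times0$ in $O(n)$ essential arcs and circles. Up to isotopy and homeomorphisms fixing $\partial F$, there are only finitely many systems of disjoint, nonparallel essential arcs and circles in~$F$. So some homeomorphism $f$ of $F$, fixing $\partial F$, takes our system to one meeting the pants curves $O(n)$ times. Apply the admissible homeomorphism $f\times\mathrm{id}$. By Lemma~\ref{lem:arcs}, applied to vertical annuli, the same bound then holds in $F\times1$. Doing this for each product, we arrange that $m_\sigma:=m_\sigma(P)=O(n)$ for every $\sigma\in\cP$.

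\smallskip\emph{Twisting.}
Normalize and decompose the new $P$ as before. Write $P=G+L$, where $G$ collects the terms having $\chi<0$ or some nonzero intersection number with~$\cP$. Then $G$ has weight $O(n)$. The surface $L$ is a union of annuli and tori, and its boundary in $\Sigma_1$ consists of some number $a_\sigma$ of copies of each $\sigma\in\cP$. Setting $\gamma:=\partial G\cap\Sigma_1$, we have
\[
\partial P\cap\Sigma_1=\gamma+\sum_\sigma a_\sigma\sigma,\qquad i(\gamma,\sigma)=m_\sigma .
\]
By a normal isotopy, put $\gamma$ and these copies in minimal position.

At each crossing, the normal sum turns either left or right from $\gamma$ onto~$\sigma$. If $a_\sigma$ and $m_\sigma$ are positive, all turns along $\sigma$ have the same direction $\eps_\sigma=\pm1$. For otherwise two adjacent opposite turns would make $i(\partial P,\sigma)<m_\sigma$. Adding $m_\sigma$ copies of $\sigma$ therefore has the effect of the Dehn twist $\tau_\sigma^{\eps_\sigma}$. When $m_\sigma>0$, write $a_\sigma=q_\sigma m_\sigma+r_\sigma$ with $0\le r_\sigma<m_\sigma$. When $m_\sigma=0$, the copies of $\sigma$ are components of $\partial P$, and we set $q_\sigma:=0$ and $r_\sigma:=a_\sigma\le n+1$. (Where $\eps_\sigma$ has not been defined, take it to be $1$.) Then
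\begin{equation}\label{eq:twist}
\partial P\cap\Sigma_1=\Bigl(\prod_\sigma\tau_\sigma^{\eps_\sigma q_\sigma}\Bigr)(\gamma'),
\qquad\text{where }\gamma':=\gamma+\sum_\sigma r_\sigma\sigma\text{ has weight }O(n).
\end{equation}

Divide $\cP$ into classes by free homotopy in~$X$. Two curves $\sigma,\sigma'$ of one class cobound an annulus, so $m_\sigma=m_{\sigma'}$. Only the classes with $m_\sigma>0$ contribute twists to~\eqref{eq:twist}, and we consider only these. The Dehn twist along the annulus is admissible and acts on $\Sigma_1$ as $\tau_\sigma\tau_{\sigma'}^{-1}$. So we can collect all the twists of a class on any one of its curves. Call the class a \emph{through} class if one of its curves cobounds an annulus with a curve of~$\Sigma_0$. In that case collect the twists on such a curve, and call it \emph{designated}.

For any other class, an annulus $A$ of $L$ with one end in the class has both ends $\sigma,\sigma'$ in it. As Hatcher~\cite{Hat} observed, the turns at the two ends of an arc of $G\cap A$ are opposite, since $X$ is oriented. Thus $\eps_\sigma=-\eps_{\sigma'}$. Summing over the class, we get $\sum\eps_\sigma a_\sigma=0$, and hence $|\sum\eps_\sigma q_\sigma|\le\#\cP$. These few twists can be absorbed into~$\gamma'$. We conclude that $\partial P\cap\Sigma_1$ is obtained from a multicurve of weight $O(n)$ by twisting about designated curves only.

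\smallskip\emph{Averaging.}
There are at most $\nu$ designated curves. This is clear if $\Sigma_1$ has at most $\nu$ punctures. Otherwise $\Sigma_0$ does, and we look at the other ends of their annuli. These are pairwise nonisotopic, and by Lemma~\ref{lem:arcs} they are nonperipheral and can be made disjoint. So again there are at most~$\nu$.

By Lemma~\ref{lem:rare}, $\partial P$ crosses the designated curves at most $(n-1)/2$ times in all. Hence at least $n/2$ of the specified curves miss them and are unaffected by the remaining twists. These curves have total weight $O(n)$, so one of them has weight at most a constant depending only on~$X$. Let $\cC$ consist of all curves up to that weight.
\end{proof}

To apply this at all scales without letting the constants accumulate, we group the layers into blocks. Set $k:=16N$. Let $N'$ be a bound, depending only on $D$, for the number of punctures of a layer~$R_{k+1}$. Set $\ell:=k+16N'+2$, and take the spheres of Proposition~\ref{prop:spheres} for this~$\ell$.

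\begin{definition}
Each sphere whose level is a multiple of $\ell$ heads a \emph{block}, the part of $M$ between its \emph{end} layers $R_0$ and~$R_{\ell-1}$. The \emph{middle} layers of the block are $R_k$ and $R_{k+1}$, and $R_{k+1}$ is the \emph{central} layer. The block contains two buffers, each running from a middle layer $\Sigma_0$ to an end layer~$\Sigma_1$. The part of $M$ outside all blocks is the \emph{gap}.
\end{definition}

We keep these terms as the layers are compressed.

\begin{lemma}\label{lem:planar}
Suppose each layer is incompressible in its block, but some middle layer is compressible in~$M$. Then some buffer contains a connected essential planar surface with $n+1\ge2$ boundary curves, $n$ of which lie in $\Sigma_1$ and bound disks in the gap.
\end{lemma}

\begin{proof}
Call a curve in a middle layer \emph{null} if it is inessential, and call a curve in an end layer \emph{null} if it is null-homotopic in the gap. If two boundary curves of a pair of pants in one of these layers are null, so is the third.

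Some middle layer has a compressing disk whose interior misses all middle layers. This disk cannot lie between the two middle layers of a block, so it lies in the union of the buffers and the gap. Make it transverse to the end layers. Among its boundary and its circles of intersection with the end layers, choose an innermost curve that is not null. The region of the disk just inside this curve is a planar surface whose other boundary curves are null. Such a surface cannot lie in the gap, so it lies in a buffer.

Among all connected planar surfaces in buffers with exactly one non-null boundary curve, let $P$ have the fewest boundary curves. It is not a disk, since the layers are incompressible. It has no inessential boundary curve and no compression, since either would give a surface with fewer boundary curves.

Consider a boundary compression of~$P$. If its arc joins two different boundary curves, the result has one boundary curve fewer, and still exactly one is non-null. If the arc joins a curve to itself, the result has two components, each with fewer boundary curves than~$P$. By our observation about pairs of pants, one of them has exactly one non-null curve. Both cases contradict the choice of $P$, so $P$ is essential. Its null curves, being essential, lie in $\Sigma_1$, and they bound disks in the gap by Dehn's lemma.
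\end{proof}

When a sphere is compressed several times, we move each compressing curve off the scars of the earlier ones. The curves then form a disjoint system on the original sphere.

\begin{proposition}\label{prop:compress}
The middle layers of all blocks can be compressed, remaining disjoint, until they are incompressible in~$M$. This can be done so that the system of curves used on each sphere of a central layer belongs, in its marking, to a finite list depending only on~$D$.
\end{proposition}

\begin{proof}
We compress the layers one disk at a time. A \emph{model} for a block is a copy of it, with its layers and meridional annuli, together with a record of the compressions made so far on its central layer. The record gives the curves used, in the original markings, and identifies the present central layer with the compressed original one. We arrange by induction that a block which has undergone $j$ compressions has a model from a finite list depending only on $D$ and~$j$. For $j=0$ this follows from Proposition~\ref{prop:spheres}(a) and~(c).

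For each model in which some layer is compressible, fix once and for all a compressing disk whose interior misses all layers. If some block has such a model, we compress along the image of this disk.

If no block does, but some middle layer is compressible in $M$, take the surface given by Lemma~\ref{lem:planar}. Apply Proposition~\ref{prop:short} to the corresponding buffer of the model. After we alter the homeomorphism from the model to the block by an admissible one, some curve of $\cC$ maps to a curve bounding a disk in the gap. Replace the interior layers of this buffer by the images of the model's layers under the new homeomorphism. This moves neither the middle layers nor any point near $K$, so the record and property~\eqref{eq:local} are preserved. Now compress $\Sigma_1$ along the disk in the gap. The block gains a $2$-handle along one of finitely many curves of its model.

In either case, there are finitely many possibilities for the new model, and no other block is affected. This completes the induction. Each compression adds a sphere to a block without adding punctures, so each block undergoes only boundedly many. The process therefore stops, and at that point all middle layers are incompressible in~$M$.
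\end{proof}

\section{Distortion bounds}

Suppose a system of curves cuts a punctured sphere into regions with two punctures each. In a ball bounded by the sphere, span the curves by disjoint disks, and place one unknotted arc in each resulting piece. We call this tangle the \emph{cap} determined by the system.

\begin{lemma}\label{lem:caps}
Suppose a sequence of compressions turns a disjoint union of punctured spheres into twice-punctured spheres. Cut $(S^3,K)$ along the original spheres, and close off both sides of each with the cap determined by its compressing curves. Then $K$ is the connect sum of the components of the resulting links.
\end{lemma}

\begin{proof}
Consider the first compressing disk. On the side where it lies, it joins a disk of the cap to form a splitting sphere for the link on that side. Passing to the compressed spheres, with the remaining curves, splits this link along that sphere. It leaves the link on the other side unchanged. So the knot types of the components do not change. After the last compression, we have cut $K$ along twice-punctured spheres into its connect summands.
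\end{proof}

\begin{theorem}\label{thm:main}
For each integer $D\ge2$ there is a constant $C(D)$ such that every tame knot with $\delta(K)\le D$ satisfies
\[
\crn(K)\le C(D)\,\bigl(s(K)+e_{1200D}(K)\bigr).
\]
\end{theorem}

\begin{proof}
Compress as in Proposition~\ref{prop:compress}. Call a block \emph{good} if its compressed central layer consists of twice-punctured spheres, and \emph{bad} otherwise.

From the central layer of each bad block choose a sphere with at least four punctures. We claim no two of these are parallel. Given two blocks, at least one of them lies outside the region $U_0$ of the other. Let $Q$ be the sphere chosen from the former and $Q'$ the sphere chosen from the latter. The layer $R_k$ of the latter block is incompressible in~$M$. If $Q$ and $Q'$ were parallel, the product between them would contain one of the kind excluded by Lemma~\ref{lem:product}, with $j=k$ and $Y=M$. This proves the claim, so there are at most $e_N(K)$ bad blocks.

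Next consider a block in the last $\ell$ levels. By Proposition~\ref{prop:spheres}(d), each component of $U_{k+1}\cap M$ originally has cyclic image in $\pi_1(M)$. Neither cutting along a disk nor adding a $2$-handle can enlarge this image. At the end these components have incompressible frontier, so their fundamental groups inject and are cyclic. Thus the block is good, and the summands of $K$ cut off inside its central layer are trivial.

Now apply Lemma~\ref{lem:caps} to the original central layers of all good blocks. We have just seen that the innermost regions give only unknots. Any other region, if it contains $b$ bad blocks, is a union of at most $C_1(1+b)$ tangles from Proposition~\ref{prop:spheres}(c), where $C_1$ is bounded. It is closed off by at most as many caps, after increasing~$C_1$. By Proposition~\ref{prop:compress}, these caps also come from a finite list.

Draw each tangle and cap from these lists once and for all, as a diagram in a planar region with its endpoints placed on the boundary circles according to the markings. Pasting the diagrams together, we see that the link of the region has a diagram with at most $C_2(1+b)$ crossings, where $C_2$ is bounded.

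The crossing number of $K$ is at most the sum of the crossing numbers of the components of all these links. The regions with $b\ge1$ contribute at most $2C_2\,e_N(K)$ in total. Among the regions with $b=0$, at most $s(K)$ have a knotted component, and each contributes at most~$C_2$. So we can take $C(D):=2C_2$.
\end{proof}

\begin{corollary}\label{cor:finite}
Fix $D$. In each of the following classes, only finitely many knot types have a representative of distortion at most~$D$:
\begin{enumerate}
\item[(i)] knots of tunnel number at most $t$;
\item[(ii)] knots of bridge number at most $b$;
\item[(iii)] hyperbolic knots of volume at most $V$;
\item[(iv)] knots whose exteriors contain no closed incompressible surface other than boundary-parallel tori.
\end{enumerate}
\end{corollary}

\begin{proof}
Only finitely many knot types have a given crossing number, so it suffices to bound $s(K)$ and $e_N(K)$ in each class.

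For (i), we have $s(K)\le t$ by Scharlemann and Schultens~\cite{SS}. The exterior has Heegaard genus at most $t+1$, so Theorem~\ref{thm:ems} bounds $e_N(K)$. Part (ii) follows because tunnel number is less than bridge number. For (iii), the exteriors are Dehn fillings of finitely many manifolds, by the theorem of J\o rgensen and Thurston~\cite[\S5.12]{Thu}; hence their tunnel numbers are bounded. The knots in (iv) have no essential meridional surface, by~\cite[Thm.~2.0.3]{CGLS}, so $s(K)\le1$ and $e_N(K)=0$.
\end{proof}

\end{document}
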